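\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\EL}{EL}
\DeclareMathOperator{\SL}{SL}
\newcommand{\F}{\mathbb{F}}
\newcommand{\GG}{\mathbf{G}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ques}[thm]{Question}

\title{Spectral gap of direct powers of alternating groups\\ up to the generation threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which direct powers of the alternating groups are expanders. For fixed $d\ge2$, the groups $A_n^{m_n}$ have $d$ generators with a uniform spectral gap, for large $n$, if and only if $\limsup \log m_n/\log n!<d-1$. The exponent $d-1$ is the one at which $d$ elements cease to generate. We also show that every $d$-generated direct product of simple alternating groups has $O(d)$ generators whose gap is bounded below by an absolute constant. As a consequence, every finitely generated Cartesian product of such groups is the profinite completion of a group with property $(\tau)$. In particular, there is a finitely generated group with property $(\tau)$ and more than $n!$ subgroups of index $n$ for every $n\ge5$, which is the growth type of a free group.
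\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Notations and conventions}

We write $[n]=\{1,\dots,n\}$, $\Alt(X)$ for the group of even permutations of a finite set $X$, and $A_n=\Alt([n])$. Permutations act on the left. For a group $H$ and a set $X$, the power $H^X$ is the group of functions $X\to H$, and its \emph{diagonal} is the subgroup of constant functions. The dual of an $\F_2$-vector space $X$ is $X^*$. For $g\in H$ and $\ell:X\to\F_2$, the element $g^\ell\in H^X$ equals $g$ where $\ell=1$ and $1$ elsewhere.

Representations are unitary. A \emph{family} of group elements may contain repetitions. Given a vector $\psi$ in a representation of a finite group $G$, an element $g$ and a subset $H$, we set
\[
\rho(g):=\|g\psi-\psi\|,\qquad \rho(H):=\max_{h\in H}\rho(h).
\]
Then $\rho(g^{-1})=\rho(g)$ and $\rho(gh)\le\rho(g)+\rho(h)$. If $H$ is a subgroup and $P_H$ is the orthogonal projection onto its fixed vectors, then
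\begin{equation}\label{eq:proj}
\|\psi-P_H\psi\|\le\rho(H)\le2\|\psi-P_H\psi\|.
\end{equation}
We keep the notation $\rho$ for any group that maps to $G$.

\subsection{Model}

Let $(m_n)_{n\ge5}$ be non-negative integers. Our groups are the Cartesian product
\begin{equation}\label{eq:model}
\GG=\prod_{n\ge5}A_n^{m_n}
\end{equation}
and its finite subproducts. If $d$ elements generate a dense subgroup of $\GG$, their projections to the $m_n$ copies of $A_n$ are distinct $d$-tuples. Hence
\begin{equation}\tag{H}\label{H}
m_n\le(n!)^d\qquad\text{for all }n\ge5 .
\end{equation}
For a single power more is known. By the formula of Hall \cite{Hal36} and the theorem of Dixon \cite{Dix69}, for fixed $d\ge2$ the largest $m$ such that $A_n^m$ is $d$-generated is
\begin{equation}\label{eq:hall}
(1+o(1))\,2^{-d}(n!)^{d-1}.
\end{equation}
The problem is to decide how much of this range survives when the generators are required to have a spectral gap.

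\subsection{Expansion of Cayley graphs}

\begin{defi}
For a family $S=(s_1,\dots,s_k)$ in a finite group $G$, let $\gap(G,S):=1-\lambda_2$, where $\lambda_2$ is the second largest eigenvalue of $\frac1{2k}\sum_i(s_i+s_i^{-1})$ on $\ell^2(G)$. A finitely generated group has \emph{property $(\tau)$} if the gaps of some finite family in all its non-trivial finite quotients are bounded away from $0$.
\end{defi}

Thus $\gap(G,S)\ge\gamma$ if and only if $\frac1k\sum_i\rho(s_i)^2\ge2\gamma$ for every unit vector of every non-trivial irreducible representation. In that case every vector of every representation satisfies
\begin{equation}\label{eq:gap}
\frac1k\sum_{i=1}^k\rho(s_i)^2\ \ge\ 2\gamma\|\psi-P_G\psi\|^2\ \ge\ \frac\gamma2\,\rho(G)^2 .
\end{equation}
The gap does not decrease in a quotient. We shall use two further elementary facts.

First, let $G$ be a direct product of simple groups and $\psi$ a unit vector of a non-trivial irreducible representation. Some simple factor has no non-zero fixed vector, so \eqref{eq:proj} gives
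\begin{equation}\label{eq:factor}
\rho(H)\ge1\qquad\text{for some simple factor $H$ of $G$.}
\end{equation}

Second, let $\omega$ be a random element of a finite abelian group $\mathcal A$ of exponent $2$. Suppose that every non-trivial character equals $-1$ at $\omega$ with probability at least $p$. Decomposing $\psi$ along characters gives
\begin{equation}\label{eq:bias}
\mathbb E\,\rho(\omega)^2\ \ge\ 4p\|\psi-P_{\mathcal A}\psi\|^2\ \ge\ p\,\rho(\mathcal A)^2 .
\end{equation}

The proofs rely on the following two theorems.

\begin{thm}[Kassabov \cite{Kas07}]\label{thm:kas}
There are $r_0$ and $\gamma_1>0$ such that every $A_n$, $n\ge5$, has a family of $r_0$ elements with gap at least $\gamma_1$.
\end{thm}

\begin{thm}[Ershov and Jaikin-Zapirain \cite{EJ10}]\label{thm:ej}
For every finitely generated associative ring $\mathcal R$ with unit, the group $\EL_3(\mathcal R)$ generated by elementary matrices has property $(T)$. In particular, there are a finite set $T\subset\EL_3(\mathcal R)$ and a constant $K$ such that $\rho(g)\le K\rho(T)$ for all $g\in\EL_3(\mathcal R)$ and every vector of every representation.
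\end{thm}

\subsection{Powers of simple groups and subgroup growth}

\paragraph{Powers of groups of Lie type.}
Lubotzky and Shomroni \cite{LS26} recently proved expansion for powers of finite simple groups of Lie type. One of their tools is a reduction \cite[Corollary 3.9]{LS26}. If one power $G^{m_0}$ with $m_0\ge|G|^{1/\beta}$ has $s$ generators with gap $\eta$, then every $d$-generated power has at most $2\beta sd$ generators with gap at least $\eta(2\beta d)^{-\log_23}$. In high rank they use elementary matrices over a finitely generated ring, which map onto many simple groups at once.

\paragraph{Powers of alternating groups.}
For $A_n$, such a reduction would need an expanding power with $m_0=e^{cn\log n}$ as its input. Matrix groups acting on vectors fall far short of this, because a matrix over $\F_2$ acting on $n$ vectors is described by about $(\log_2 n)^2$ bits, while a permutation of $n$ points needs about $n\log_2 n$. Bartholdi and Kassabov \cite{BK23} used polynomial automorphisms to construct groups with property $(T)$ that map onto large powers of alternating groups. To our knowledge, no earlier construction reaches $e^{cn\log n}$ factors, for any $c>0$ and any bounded number of generators.

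\paragraph{Subgroup growth.}
A $k$-generated group has at most $n\,(n!)^{k-1}$ subgroups of index $n$, and non-abelian free groups attain this bound asymptotically \cite{LS03}. It is natural to ask whether property $(\tau)$ forces a slower type of growth. Groups with $(\tau)$ and many finite quotients were built by Kassabov and Nikolov \cite{KN06} and in \cite{BK23}. Golod--Shafarevich groups with property $(T)$ give lower bounds of the form $\exp(n^\beta)$ along a subsequence; see \cite{Ers11} and its appendices by Jaikin-Zapirain. We show that $(\tau)$ is compatible with the fastest type of growth.

Here is a simplified form of our results.

\begin{thm}\label{thm:simple}
There is $\gamma>0$ such that, for all large $n$, every $2$-generated power of $A_n$ has three generators with gap at least $\gamma$.
\end{thm}

\section{Main results}

The first theorem covers all products of alternating groups. Its number of generators has the optimal order, and its gap does not depend on $d$.

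\begin{thm}\label{thm:main}
There are absolute constants $K$ and $\gamma>0$ with the following property. If $\GG$ satisfies \eqref{H} for an integer $d\ge1$, then $\GG$ contains a family of at most $Kd$ elements with gap at least $\gamma$ in every non-trivial finite subproduct.
\end{thm}

The second theorem gives the exact exponent when the number of generators is prescribed.

\begin{thm}\label{thm:sharp}
Fix $d\ge2$ and a sequence of positive integers $(m_n)$. The following are equivalent.
\begin{enumerate}
\item There is $\gamma>0$ such that, for all large $n$, the group $A_n^{m_n}$ has a family of $d$ elements with gap at least $\gamma$.
\item $\displaystyle\limsup_{n\to\infty}\frac{\log m_n}{\log n!}<d-1$.
\end{enumerate}
\end{thm}

Kassabov and Nikolov \cite{KN06} proved that a topologically finitely generated group of the form \eqref{eq:model} is the profinite completion of a finitely generated group. The third theorem adds property $(\tau)$ with no further condition.

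\begin{thm}\label{thm:tau}
If $\GG$ satisfies \eqref{H} for some $d$, then $\GG$ has a finitely generated dense subgroup with property $(\tau)$ whose profinite completion is $\GG$.
\end{thm}

\section{Possible improvements}

Our argument ends by isolating one simple factor through \eqref{eq:factor}. It therefore controls only representations with finite image, and we do not obtain property $(T)$.

\begin{ques}
Is there a group with property $(T)$ and at least $(n!)^c$ subgroups of index $n$, for some $c>0$ and infinitely many $n$?
\end{ques}

We have not optimized any constant. In particular, we do not determine the rate at which the best gap in Theorem \ref{thm:sharp} tends to $0$ as the exponent approaches $d-1$. The proof in Section \ref{sec:nec} shows that it is at most linear in the distance to $d-1$.

\section{Some applications}

\subsection{The largest $d$-generated power}

Let $G_n$ be the largest $d$-generated power of $A_n$, with $d\ge2$ fixed. By \eqref{eq:hall} its exponent in Theorem \ref{thm:sharp} is exactly $d-1$. So no choice of $d$ generators makes the $G_n$ a family of expanders, while some choice of $d+1$ generators does. Taking $d=2$ and passing to quotients gives Theorem \ref{thm:simple}.

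\subsection{Diameter and mixing}

Fix $d\ge2$ and $\epsilon>0$. For large $n$ and $m\le(n!)^{d-1-\epsilon}$, the group $A_n^m$ has $d$ generators for which the diameter and the mixing time of the lazy walk are $O(mn\log n)$. Indeed, a uniform gap bounds both by a multiple of the logarithm of the order. Counting words shows that this is optimal up to a constant.

\subsection{Subgroup growth}

Apply Theorem \ref{thm:tau} with $m_n=(n!)^d$. The point stabilizers in each factor $A_n$ pull back to $n$ subgroups of index $n$, and different factors give subgroups with different normal cores. So for every $d$ there is a finitely generated group with property $(\tau)$ and at least $n\,(n!)^d$ subgroups of index $n$, for all $n\ge5$.

\section{Overview of the proofs}

We follow the method of Shalom \cite{Sha99} and Kassabov \cite{Kas07}, which bounds $\rho$ on larger and larger subgroups. By \eqref{eq:factor} it is enough to bound it on each simple factor separately.

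Section \ref{sec:inter} provides a bounded family that controls the diagonal copy $\Delta_n$ of $A_n$ in $A_n^{m}$. From then on, every element of $\Delta_n$ can be used at the cost of a bounded number of generators.

The main idea is in Section \ref{sec:codes}. We index the factors by permutations $\pi$ of a vector space $\Omega$ over $\F_2$, with $|\Omega|$ of order $n$, and we add one generator $h$ that acts as $\pi$ in the factor indexed by $\pi$. This generator stores a number of bits of order $n\log n$ about the factor. Each of these bits can be read by a word of bounded length in $h$ and $\Delta_n$. If the permutations $\pi$ lie in one coset of a linear code with large distance, the bits form a small-bias family of linear forms, in the sense of Naor and Naor \cite{NN93}. Then \eqref{eq:bias} controls the elements attached to \emph{all} linear forms.

Section \ref{sec:core} passes from linear forms to arbitrary functions, and so to the indicator function of a single factor. It does so one dimension at a time. The number of steps is unbounded, but the losses form a convergent product. The theorems are deduced in Section \ref{sec:proofs}.

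\section{Intermediate constructions}\label{sec:inter}

\subsection{Products of involutions}

For $1\le N\le n/4$, let $\mathcal Z_{n,N}$ be the set of products of $2N$ disjoint transpositions of $[n]$. It is a single conjugacy class of $A_n$. The following lemma is standard. In it and below, the identity is allowed as an involution.

\begin{lem}\label{lem:cover}
Let $n\ge5$. Every element of $A_n$ is a product of four even involutions. It is also a product of an even number, at most $4n/N$, of elements of $\mathcal Z_{n,N}$.
\end{lem}

\begin{proof}
Every permutation is a product of two involutions. If both are odd, the product has the form $\alpha\tau\tau'\beta$, with $\alpha,\beta$ even involutions and $\tau,\tau'$ transpositions. The element $\tau\tau'$ is an even involution or a $3$-cycle, and a $3$-cycle is a product of two double transpositions because $n\ge5$. This proves the first claim.

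An even involution is a product of at most $\lceil n/4N\rceil\le n/2N$ involutions, each made of at most $N$ disjoint double transpositions. Each of these is a product of two elements of $\mathcal Z_{n,N}$. On each of its quadruples, use the two other non-trivial elements of the Klein group. Then add disjoint quadruples until there are $N$, and on each new one use the same double transposition twice.
\end{proof}

Since $z^2=1$ for $z\in\mathcal Z_{n,N}$, the number of factors can be raised to any larger even number.

\subsection{One factor in each degree}

The next lemma is obtained by the methods of \cite{Kas07,KN06}.

\begin{lem}\label{lem:diag}
There are $\gamma_0>0$ and a finite family $S_0$ in $\prod_{n\ge5}A_n$ with gap at least $\gamma_0$ in every non-trivial finite subproduct.
\end{lem}

\begin{proof}
For $n\ge8^4$, define $s=s(n)\ge4$ by $8^s\le n<8^{s+1}$. Map the free algebra $\mathcal R=\F_2\langle x,y,w\rangle$ onto $\mathrm M_s(\F_2)$ as follows. Send $x,y$ to a pair of algebra generators depending only on $s$, and send $w$ to a matrix $w_n$. Since $8^{s+1}\le2^{s^2}$, we may take the $w_n$ distinct among the integers $n$ with a given $s$.

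The kernels are distinct maximal ideals, because an automorphism of $\mathrm M_s(\F_2)$ that fixes two generators is trivial. By the Chinese remainder theorem, $\EL_3(\mathcal R)$ maps onto every finite product of the groups $\SL_{3s(n)}(\F_2)$. We embed $\SL_{3s}(\F_2)$ in $A_n$ through its action on $8^s$ vectors. A transvection becomes an element $z_n\in\mathcal Z_{n,N}$ with $N=8^{s-1}>n/64$.

Let $\sigma_{n,1},\dots,\sigma_{n,r_0}$ be the generators of Theorem \ref{thm:kas}. By Lemma \ref{lem:cover},
\[
\sigma_{n,i}=\prod_{j=1}^{256}u_{n,i,j}\,z_n\,u_{n,i,j}^{-1}\qquad\text{for some }u_{n,i,j}\in A_n .
\]
Let $S_0$ consist of the image of the set $T$ of Theorem \ref{thm:ej}, the $256r_0$ sequences $(u_{n,i,j})_{n\ge 8^4}$, and all elements of the factors $A_n$ with $n<8^4$.

Fix a finite subproduct and one of its factors $A_n$ with $n\ge8^4$. The element equal to $z_n$ in this factor and to $1$ in the others lies in the image of $\EL_3(\mathcal R)$, so it has displacement $O(\rho(S_0))$. The same then holds for each $\sigma_{n,i}$ placed in this factor. By \eqref{eq:gap}, $\rho(A_n)=O(\rho(S_0))$ with an absolute constant. This bound is trivial for $n<8^4$, and \eqref{eq:factor} concludes.
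\end{proof}

\subsection{Two generators, one of small support}

The next lemma is needed only for Theorem \ref{thm:sharp}. It is the construction of Reiner \cite{Rei26}, based on a trick of Hall \cite{Hal61}. We repeat it in order to keep track of the support.

\begin{lem}\label{lem:two}
For every $\epsilon\in(0,1)$ there is $\gamma>0$ such that, for all large $n$, the group $A_n$ has a pair $(x,y)$ with gap at least $\gamma$, where $y$ is an involution moving at most $\epsilon n$ points.
\end{lem}

\begin{proof}
Put $s=8r_0+1$ and $k=2\lfloor\epsilon n/2^{s+3}\rfloor$. Let $x$ be the translation by $k$ on $\mathbb Z/n\mathbb Z$, which is even because $k$ is even. Let $J=\{0,\dots,2k-1\}$ and $J_t=x^{2t}J$. The intervals $J_t$ with $-2^s<t\le2^s$ are disjoint.

A double transposition is the square of a product of two involutions of its four points, hence so is every even involution on its support. By Lemma \ref{lem:cover} there are therefore involutions $u_1,\dots,u_{s-1}$ of $J$ such that each of Kassabov's generators of $\Alt(J)$ is a product of four elements $(u_iu_{i'})^2$ with $i\ne i'$. Let $y$ act on $J_{2^i}$ as the translated copy of $u_i$ for $1\le i\le s$, where $u_s$ is a transposition or the identity, chosen to make $y$ even. Then $y$ moves at most $2ks\le\epsilon n$ points.

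The involution $y_i=x^{-2^{i+1}}yx^{2^{i+1}}$ acts on $J_{2^j-2^i}$ as a copy of $u_j$. For $i\neq i'$, the sets $\{2^j-2^i\}_j$ and $\{2^j-2^{i'}\}_j$ meet only in $0$. Hence $(y_iy_{i'})^2=(u_iu_{i'})^2$, and \eqref{eq:gap} gives $\rho(\Alt(J))=O(\rho(x)+\rho(y))$. The same holds for the groups $\Alt(x^tJ)$ with $0\le t\le n/k$, with a constant depending on $\epsilon$.

If $|X\cap Y|\ge\max(2,|Y\setminus X|)$, then $\Alt(X\cup Y)=\Alt(X)\Alt(Y)\Alt(X)$. Indeed, given $g$, choose $\alpha\in\Alt(X)$ with $\alpha g(Y\setminus X)\subset Y$, and then $\beta\in\Alt(Y)$ such that $\beta\alpha g$ fixes $Y\setminus X$ pointwise. Both parities can be corrected by a transposition in $X\cap Y$. Adding the intervals $x^tJ$ one at a time, we write $A_n$ as a product of a bounded number of the groups $\Alt(x^tJ)$. So $\rho(A_n)=O_\epsilon(\rho(x)+\rho(y))$, and \eqref{eq:factor} concludes.
\end{proof}

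\section{From linear forms to all functions}\label{sec:core}

From now on $L=A_5$ and $a=(12)(34)\in L$. The non-trivial irreducible representations of $L$ have dimension at least $3$, and every element of $L$ is a product of two conjugates of $a$.

\begin{prop}\label{prop:core}
Let $X$ be a finite vector space over $\F_2$, and identify $L$ with the diagonal of $L^X$. For every vector of every representation of $L^X$,
\[
\rho(L^X)\le25\Big(\rho(L)+\max_{\ell\in X^*}\rho(a^\ell)\Big).
\]
\end{prop}

The point is that the constant does not depend on $\dim X$. Bounding the angle between two fixed spaces through the dimensions of representations is a technique of \cite{EJ10}, used for powers in \cite{LS26}. Here we apply it to a growing number of subgroups at once. An induction with a convergent product of losses was used by Carlen, Carvalho and Loss \cite{CCL03} for Kac's walk.

\begin{lem}\label{lem:gram}
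Let $Y$ be a finite vector space over $\F_2$. For $v\in Y\setminus\{0\}$, let $P_v$ be the projection onto the vectors fixed by the subgroup of $v$-periodic functions in $L^Y$. In every non-trivial irreducible representation of $L^Y$,
\[
\Big\|\sum_{v\ne0}P_v\Big\|\le\frac53 .
\]
\end{lem}

\begin{proof}
The representation is $\bigotimes_{y\in Y}V_y$ with $V_y$ irreducible, and the set $J$ of those $y$ for which $V_y$ is non-trivial is not empty. The projection $P_v$ is the tensor product, over the pairs $\{y,y+v\}$, of the projections onto the $L$-fixed vectors of $V_y\otimes V_{y+v}$. By Schur's lemma such a fixed space is zero unless $V_{y+v}\cong V_y^*$. In that case it is spanned by a unit vector whose matrix in orthonormal bases is $(\dim V_y)^{-1/2}$ times a unitary matrix.

So $P_v$ is either zero or the projection onto a unit vector $e_v$, and in the second case $J+v=J$. Let $s$ be the order of the group $\{v:J+v=J\}$. Then $s\le|J|$, and at most $s-1$ of the $P_v$ are non-zero. If $s\le2$ we are done.

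Suppose that $v\ne w$ and that $P_v,P_w$ are non-zero. The scalar product $\langle e_v,e_w\rangle$ factors over the cosets of $\{0,v,w,v+w\}$. On one coset the four spaces have the same dimension $k$, and the two pairings form a cycle of length four. The corresponding factor is $k^{-2}$ times the trace of a unitary matrix of size $k$, so its modulus is at most $1/k$. Since $J$ is a union of $|J|/4$ cosets,
\[
|\langle e_v,e_w\rangle|\le3^{-|J|/4}\le3^{-s/4}.
\]
The norm of $\sum_vP_v$ is the norm of the Gram matrix of the $e_v$, which is at most $1+(s-2)3^{-s/4}$. This equals $5/3$ for $s=4$ and $s=8$, and is smaller for the larger powers of $2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:core}]
We may assume $X\neq0$. For a subspace $U\le X^*$, let $L[U]\le L^X$ be the group of functions that are constant on the cosets of the annihilator $U^\perp$. Put
\[
q_t:=\max_{\dim U=t}\|\psi-P_{L[U]}\psi\|^2 .
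\]
Let $\dim U=t\ge2$ and $Y=X/U^\perp$, so that $L[U]=L^Y$. The groups of $v$-periodic functions on $Y$ are the groups $L[U']$, where $U'$ runs over the $2^t-1$ hyperplanes of $U$. The vector $\phi=\psi-P_{L[U]}\psi$ lies in a sum of non-trivial irreducible representations of $L^Y$, and $\psi-P_v\psi=\phi-P_v\phi$. By Lemma \ref{lem:gram},
\[
(2^t-1)\,q_{t-1}\ \ge\ \sum_{v\ne0}\|\phi-P_v\phi\|^2\ \ge\ \Big(2^t-1-\frac53\Big)\|\phi\|^2 .
\]
Therefore $q_{t-1}\ge(1-\theta_t)q_t$, where $\theta_t=\frac5{3(2^t-1)}$. We have $\theta_2=5/9$ and $\sum_{t\ge3}\theta_t\le2\theta_3=10/21$, so
\[
\prod_{t\ge2}(1-\theta_t)\ge\frac49\cdot\frac{11}{21}>\frac15 .
\]
Hence $q_{\dim X}\le5q_1$, and \eqref{eq:proj} gives $\rho(L^X)\le5\max_{\ell\ne0}\rho(L[\F_2\ell])$.

An element of $L[\F_2\ell]$ has the form $g\,a_1^\ell a_2^\ell$, with $g\in L$ and $a_1,a_2$ conjugate to $a$ in $L$. Its displacement is at most $5\rho(L)+2\rho(a^\ell)$, which proves the proposition.
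\end{proof}

\section{Codes of permutations}\label{sec:codes}

\subsection{Many permutations in one coset}

Let $\Omega$ be an $\F_2$-vector space with $N\ge4$ elements. Let $D,R\ge1$ be integers, and set $I=[D]\times[R]$ and $M=DRN$. We view a tuple $\pi=(\pi_{i,r})\in\Alt(\Omega)^I$ as the element $(i,r,b)\mapsto\pi_{i,r}(b)$ of the vector space $\Omega^{I\times\Omega}$. The \emph{weight} of an element of this space is the number of its $M$ coordinates that are non-zero.

\begin{defi}
Let $0<\delta<1$. A non-empty set $\Pi\subset\Alt(\Omega)^I$ is \emph{$\delta$-coded} if it lies in one coset of an $\F_2$-subspace $C\le\Omega^{I\times\Omega}$ whose non-zero elements all have weight at least $\delta M$.
\end{defi}

A non-empty subset of a $\delta$-coded set is $\delta$-coded.

\begin{lem}\label{lem:count}
For every non-empty $\mathcal P\subset\Alt(\Omega)$ there is a $\delta$-coded set $\Pi\subset\mathcal P^I$ with
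\[
|\Pi|\ge\big(|\mathcal P|\,2^{-N}N^{-\delta N}\big)^{DR}.
\]
\end{lem}

\begin{proof}
This is the Gilbert--Varshamov argument. Take $C$ maximal among the subspaces whose non-zero elements have weight at least $\delta M$. Every coset $w+C$ contains an element of weight less than $\delta M$, since otherwise $C\cup(w+C)$ would be a larger such subspace. So there are at most $2^MN^{\delta M}$ cosets. Intersect $\mathcal P^I$ with the coset that contains most of its elements.
\end{proof}

\subsection{Reading the code}

Let $n\ge(R+5)N$. Inside $[n]$ we fix pairwise disjoint sets: a copy of $\Omega\times[5]$, called the \emph{workspace}, and copies $\Omega_1,\dots,\Omega_R$ of $\Omega$, called the \emph{registers}. The sets $\{b\}\times[5]$ are the \emph{blocks}.

\begin{prop}\label{prop:read}
Let $\Pi$ be $\delta$-coded and let $G=A_n^\Pi\times G'$, where $G'$ is any finite group. Let $\Delta_n$ be the diagonal of $A_n^\Pi$. For $i\in[D]$, let $h_i\in G$ be an element whose component at each $\pi\in\Pi$ fixes the workspace pointwise and acts on each register $\Omega_r$ as $\pi_{i,r}$. Then, for every vector of every representation of $G$ and every simple factor $H$ of $A_n^\Pi$,
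\[
\rho(H)\le11000\,\frac nN\,\frac\eta{\sqrt\delta},\qquad\text{where}\quad \eta^2:=\rho(\Delta_n)^2+\frac1D\sum_{i=1}^D\rho(h_i)^2 .
\]
\end{prop}

\begin{proof}
Put $\beta=\rho(\Delta_n)$. Fix $\pi^0\in\Pi$, so that $\Pi-\pi^0\subset C$. Define a homomorphism
\[
\Theta:(L^C)^\Omega\longrightarrow A_n^\Pi\le G
\]
as follows. The component of $\Theta((f_b)_{b\in\Omega})$ at $\pi$ acts on the block $\{b\}\times[5]$ as $f_b(\pi-\pi^0)$, and fixes all points outside the workspace. For $f:\Omega\to L$, let $[f]\in\Delta_n$ be the element acting on the block $\{b\}\times[5]$ as $f(b)$ in every factor. Finally let $\mathcal A=(C^*)^\Omega$. This abelian group maps to $G$ by the homomorphism $(\ell_b)_b\mapsto\Theta((a^{\ell_b})_b)$.

\medskip\noindent\emph{Step 1: reading one bit into each block.}
Fix $(i,r)\in I$, $u\in\Omega$ and $\lambda\in\Omega^*$. For $s\in[5]$, let $t_s\in\Delta_n$ exchange $\Omega_r$ with $\Omega\times\{s\}$. Let $\tau_u\in\Delta_n$ act on the workspace by $(b,s)\mapsto(b+u,s)$. These permutations are even because $4$ divides $N$.

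In the factor $\pi$, the element $t_sh_it_s$ acts as $\pi_{i,r}$ on $\Omega\times\{s\}$ and fixes the rest of the workspace. So the element
\[
g:=\Big(\prod_{s=1}^5t_sh_it_s\Big)\tau_u
\]
preserves the workspace and maps $(b,s)$ to $(\pi_{i,r}(b+u),s)$. Moreover $\rho(g)\le11\beta+5\rho(h_i)$.

For every $f$, the conjugate $g^{-1}[f]g$ is trivial in $G'$ and outside the workspace. In the factor $\pi$ it acts on the block $\{b\}\times[5]$ as $f(\pi_{i,r}(b+u))$. Let $c=(13)(24)\in L$ and
\[
y:=g^{-1}\,[c^\lambda]\,g\cdot\big[b\mapsto c^{\lambda(\pi^0_{i,r}(b+u))}\big].
\]
In the factor $\pi=\pi^0+w$, the element $y$ acts on the block $\{b\}\times[5]$ as $c^{\lambda(w_{i,r}(b+u))}$. We have $\rho(y)\le24\beta+10\rho(h_i)$.

\medskip\noindent\emph{Step 2: selecting blocks.}
Choose $\sigma\in L$ with $\sigma c\sigma^{-1}=(14)(23)$, so that $c\cdot\sigma c\sigma^{-1}=a$. For $B\subset\Omega$, let $x=[\sigma^{\mathbf 1_B}]$. The element $y\,xyx^{-1}$ is trivial on the blocks outside $B$, because $c^2=1$. It is therefore the image of the element $\omega=(\ell_b)_b\in\mathcal A$ given by
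\[
\ell_b(w)=\mathbf 1_B(b)\,\lambda\big(w_{i,r}(b+u)\big),\qquad w\in C .
\]
Consequently
\begin{equation}\label{eq:omega}
\rho(\omega)\le50\beta+20\rho(h_i).
\end{equation}

\medskip\noindent\emph{Step 3: all linear forms.}
Now choose $i,r,u,\lambda,B$ independently and uniformly. A non-trivial character of $\mathcal A$ has the form
\[
(\ell_b)_b\longmapsto(-1)^{\sum_b\ell_b(w^b)},
\]
where $w^b\in C$ for all $b$, and $w^{b_0}\ne0$ for some $b_0$. The triple $(i,r,b_0+u)$ is uniform in $I\times\Omega$, so $w^{b_0}_{i,r}(b_0+u)\ne0$ with probability at least $\delta$. Given this, $\lambda$ takes the value $1$ on this vector with probability $1/2$. Given that too, adding $b_0$ to $B$ or removing it changes the sign of the character.

Hence the character equals $-1$ at $\omega$ with probability at least $\delta/4$. By \eqref{eq:bias}, \eqref{eq:omega} and the Cauchy--Schwarz inequality,
\[
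\rho(\mathcal A)^2\le\frac4\delta\,(50^2+20^2)\,\eta^2,\qquad\text{so}\qquad\rho(\mathcal A)\le108\,\frac\eta{\sqrt\delta}.
\]

\medskip\noindent\emph{Step 4: one factor.}
Map $L^C$ to $G$ by $f\mapsto\Theta((f)_{b\in\Omega})$, using the same function on every block. The constant functions map into $\Delta_n$, and the elements $a^\ell$ with $\ell\in C^*$ map into the image of $\mathcal A$. Proposition \ref{prop:core} gives
\[
\rho(L^C)\le25\big(\beta+\rho(\mathcal A)\big)\le2725\,\frac\eta{\sqrt\delta}.
\]
Let $H$ be the factor indexed by $\pi$. The function equal to $a$ at $\pi-\pi^0$ and to $1$ elsewhere maps to an element $z\in H$ that belongs to the class $\mathcal Z_{n,N}$. Every conjugate of $z$ in $H$ is a conjugate by an element of $\Delta_n$, so it has displacement at most $2727\,\eta/\sqrt\delta$. By Lemma \ref{lem:cover}, every element of $H$ is a product of at most $4n/N$ such conjugates.
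\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:main}}

We ignore the degrees $n$ with $m_n=0$. The family is the union of three kinds of subfamilies.

\paragraph{The diagonal.}
Take the image of the family $S_0$ of Lemma \ref{lem:diag} in $\prod_n\Delta_n\le\GG$, and repeat it $d$ times.

\paragraph{Large degrees.}
Let $N$ be the power of $2$ in $(n/12,n/6]$. Take $R=1$, $\delta=1/2$, $D=30d$ and $\mathcal P=\Alt(\Omega)$. Lemma \ref{lem:count} gives a $\frac12$-coded set $\Pi$ with
\[
\log|\Pi|\ge D\Big(\frac12N\log N-O(N)\Big)\ge D\Big(\frac{n\log n}{24}-O(n)\Big)\ge d\log n!
\]
for all $n\ge n_0$, where $n_0$ is absolute. By \eqref{H} we may pass to a subset of size $m_n$ and use it to index the factors of degree $n$. Take $h_1,\dots,h_D\in\GG$ whose components are as in Proposition \ref{prop:read} in all degrees $n\ge n_0$ simultaneously.

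\paragraph{Small degrees.}
Let $k=d\lceil\log_2n_0!\rceil$ and $X=\F_2^k$. There are forms $\ell_1,\dots,\ell_{8k}\in X^*$ such that at least a quarter of them equal $1$ at each non-zero vector. Indeed, by Hoeffding's inequality, uniform random forms fail with probability at most $2^ke^{-k}<1$. For each $n<n_0$, index the factors of degree $n$ by a subset of $X$. Restriction to this subset and the inclusion $L\le A_n$ give a homomorphism $L^X\to A_n^{m_n}$. Take the images of $a^{\ell_1},\dots,a^{\ell_{8k}}$.

\paragraph{Conclusion.}
The whole family has at most $Kd$ elements, with $K$ absolute, and each subfamily has at least $d$. It suffices to bound the gap in $\prod_{n\le n'}A_n^{m_n}$ for each $n'$. Let $\psi$ be a unit vector of a non-trivial irreducible representation of this group, and let $\zeta^2$ be the mean of $\rho^2$ over the whole family. The mean of $\rho^2$ over each subfamily is at most $K\zeta^2$. In what follows, all implied constants are absolute.

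Lemma \ref{lem:diag} and \eqref{eq:gap} give $\rho(\Delta_n)=O(\zeta)$ for all $n$. For a simple factor $H$ of degree $n\ge n_0$, Proposition \ref{prop:read} then gives $\rho(H)=O(\zeta)$.

For $n<n_0$, inequality \eqref{eq:bias} on $X^*$ with $p=1/4$ gives $\rho(a^\ell)=O(\zeta)$ for all $\ell\in X^*$. By Proposition \ref{prop:core}, the element $a$ placed in any single factor $H$ has displacement $O(\zeta)$. Conjugating by $\Delta_n$ and using Lemma \ref{lem:cover} with $N=1$, we again get $\rho(H)=O(\zeta)$.

By \eqref{eq:factor}, $\zeta$ is bounded below by an absolute positive constant. \qed

\subsection{Proof of Theorem \ref{thm:sharp}: sufficiency}

Assume (2), and choose $\epsilon\in(0,1/10)$ such that
\[
\limsup_{n\to\infty}\frac{\log m_n}{\log n!}<(d-1)(1-7\epsilon)(1-2\epsilon).
\]
Implied constants now depend on $d$ and $\epsilon$, and $n$ is large. Let $p\ge1/\epsilon$ be a fixed odd prime, and let $(x,y)$ be the pair of Lemma \ref{lem:two}.

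Let $N$ be the power of $2$ in $(\epsilon n/2,\epsilon n]$, and put $R=\lfloor(1-\epsilon)n/N\rfloor-5$. Then $RN\ge(1-7\epsilon)n$, and we can place the workspace and the $R$ registers outside the support of $y$. Let $\mathcal P$ be the set of permutations of $\Omega$ that have $f=\lfloor N/p\rfloor$ cycles of length $p$ and fix the other points. They are even, and
\[
\log|\mathcal P|=\log\frac{N!}{p^f\,f!\,(N-pf)!}\ge(1-\epsilon)N\log N-O(N).
\]
Lemma \ref{lem:count} with $D=d-1$ and $\delta=\epsilon$ gives an $\epsilon$-coded set $\Pi\subset\mathcal P^I$ with
\[
\log|\Pi|\ge(d-1)(1-7\epsilon)(1-2\epsilon)\,n\log n-O(n)\ge\log m_n .
\]
We pass to a subset of size $m_n$. Let $h_1,\dots,h_{d-1}\in A_n^\Pi$ be as in Proposition \ref{prop:read} and trivial outside the registers. Regard $x$ and $y$ as elements of $\Delta_n$, and consider the $d$ elements
\[
S=(x,\ yh_1,\ h_2,\ \dots,\ h_{d-1}).
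\]
The elements $y$ and $h_1$ commute, and $y^2=h_1^p=1$. Hence $y=(yh_1)^p$ and $h_1=(yh_1)^{p+1}$. So $\rho(y)$ and all the $\rho(h_i)$ are $O(\rho(S))$. Lemma \ref{lem:two} and \eqref{eq:gap} give $\rho(\Delta_n)=O(\rho(S))$. Proposition \ref{prop:read} then gives $\rho(H)=O(\rho(S))$ for every simple factor $H$, and \eqref{eq:factor} proves (1). \qed

\subsection{Proof of Theorem \ref{thm:sharp}: necessity}\label{sec:nec}

Let $(g_1,\dots,g_d)$ have gap at least $\gamma\in(0,1]$ in $A_n^m$, and write $g_i^{(j)}$ for the component of $g_i$ in the factor $j$.

For $j\ne j'$, let $A_n^m$ act on complex $n\times n$ matrices, with the Hilbert--Schmidt norm, by $Z\mapsto g^{(j)}Z(g^{(j')})^{-1}$. The fixed vectors are the constant matrices, and a permutation matrix $\sigma$ is at squared distance $n-1$ from them. So \eqref{eq:gap} gives, for every permutation $\sigma$,
\begin{equation}\label{eq:far}
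\#\big\{(i,t)\in[d]\times[n]:\ g_i^{(j)}\sigma(t)\ne\sigma g_i^{(j')}(t)\big\}\ \ge\ d\gamma(n-1)\ >\ k:=\lfloor\gamma n\rfloor .
\end{equation}

For each $j$, form the directed graph on $[n]$ with an edge labelled $i$ from $t$ to $g_i^{(j)}(t)$. It is connected and has $dn$ edges. Since $k\le n$ and $d\ge2$, we can delete $k$ edges outside a spanning tree. Call the result $\mathcal G_j$. By \eqref{eq:far}, the edge-labelled graphs $\mathcal G_1,\dots,\mathcal G_m$ are pairwise non-isomorphic.

Each $\mathcal G_j$ is connected and has at most one incoming and one outgoing edge of each label at each vertex. An automorphism is therefore determined by the image of one vertex, and $\mathcal G_j$ has at least $(n-1)!$ distinct copies on the vertex set $[n]$. Such a copy is specified by the set of missing pairs $(i,t)$ and the endpoints of the other edges. Hence
\[
m\,(n-1)!\le2^{dn}\,n^{dn-k}.
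\]
This gives $\log m\le(d-1-\gamma)\,n\log n+O(n)$, so (1) implies (2). \qed

\subsection{Proof of Theorem \ref{thm:tau}}

We use the idea of frame subgroups of Kassabov and Nikolov \cite{KN06}. We enlarge the family $S$ of Theorem \ref{thm:main} to a finitely generated group $\Gamma$ all of whose finite quotients factor through finite subproducts of $\GG$. Since $S$ generates every finite subproduct, such a group is dense and has profinite completion $\GG$. It has property $(\tau)$ by Theorem \ref{thm:main}.

The factors of degree less than $75$ form a finite group, which can be added to $\Gamma$ as a direct factor. So we assume that all degrees are at least $75$. Let $\GG_0\le\GG$ be the normal subgroup of finitely supported elements.

\paragraph{Construction.}
In a factor $A_n$, let $e$ be the largest integer with $5^e\le n/3$, and identify $[5]^e$ with a subset of $[n]$. Let $L$ act on the first coordinate. Let $t$ shift the coordinates cyclically, with its parity corrected if necessary by a transposition outside $[5]^e$. Doing this in every factor defines a subgroup $L\le\GG$ and an element $t\in\GG$. For each $i\ge1$, the groups $L$ and $t^iLt^{-i}$ commute in every factor with $e>i$. So they commute modulo $\GG_0$.

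Let $z\in\GG$ be the image of $a\in L$. In a factor $A_n$ it lies in $\mathcal Z_{n,N}$, where $N=5^{e-1}$ satisfies $n/75<N\le n/15$. By Lemma \ref{lem:cover}, every element of $\GG$ is a product of exactly $300$ conjugates of $z$. Write $t$ and each member of $S$ in this way.

For each conjugate $z'$ that occurs, choose a conjugate $z''$ whose support is disjoint from those of $z$ and $z'$ in every factor. This is possible since $12N\le n$. There is an embedding of $A_8$ in $\GG$ sending $(12)(34)$ to $z$ and $(56)(78)$ to $z''$: in each factor, let $A_8$ act on $N$ copies of $[8]$ that partition the union of the two supports. In the same way $z''$ and $z'$ lie in a copy of $A_8$. Let $\Gamma$ be generated by $L$ and these finitely many copies of $A_8$. It contains $t$ and $S$.

\paragraph{Finite quotients.}
Put $\Gamma_0=\Gamma\cap\GG_0$. In a finite quotient of $\Gamma/\Gamma_0$, some power $t^i$ with $i\ge1$ is trivial. So the image of $L$ is abelian, hence trivial. Then $z$ has trivial image, and by simplicity so do all the copies of $A_8$. Thus $\Gamma/\Gamma_0$ has no non-trivial finite quotient.

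Let $H$ be a simple factor of $\GG$. As $\Gamma$ maps onto $H$, some $g\in\Gamma_0$ has a non-trivial component in $H$. By density, there is $g'\in\Gamma$ that does not commute with $g$ in $H$ and is trivial in the other factors of the finite support of $g$. Then $1\ne[g,g']\in\Gamma\cap H$. Since $\Gamma\cap H$ is normal in $H$, we get $H\le\Gamma$. Hence $\Gamma_0=\GG_0$.

Finally, let $\Lambda$ be a normal subgroup of finite index in $\Gamma$. The simple factors not contained in $\Lambda$ have commuting non-abelian simple images in $\Gamma/\Lambda$, so there are finitely many of them. Let $F$ be their product. Then $\Gamma=F\times\Gamma'$, where $\Gamma'$ is the kernel of the projection to $F$. We have $\Gamma'\cap\GG_0\le\Lambda$, and $\Gamma'/(\Gamma'\cap\GG_0)\cong\Gamma/\Gamma_0$ has no non-trivial finite quotient. Therefore $\Gamma'\le\Lambda$, and $\Gamma\to\Gamma/\Lambda$ factors through $F$. \qed

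\end{document}
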